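# Polynomial-Time Equivalence of Gaussian Covariance Models and Wigner Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** The spiked covariance model and the spiked Wigner model appear to share their statistical and computational thresholds, but reductions between them have been known only in parts of the parameter range. We give polynomial-time reductions in both directions whenever the sample size $n$ is at least the dimension $d$. They preserve the dimension and the planted vector, assume nothing about that vector, and allow spikes of either sign. For weak spikes and $n/d\to\infty$, they lose a vanishing fraction of the signal. We also show that, once $n\ge Cd\log n$, observing $n$ Gaussian vectors with any well-conditioned covariance matrix is equivalent, up to a constant factor in $n$, to observing that matrix or its inverse in white noise. The proofs factor a Gaussian law into one-step predictions and modify each factor, as in the analysis of Vecchia's approximation.

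## I. Introduction

Principal component analysis in high dimensions is usually studied in one of two models. Call a random matrix *standard* if its entries are independent $N(0,1)$ variables. Let $\mathcal C(\Sigma,n)$ be the law of a $d\times n$ matrix with independent $N(0,\Sigma)$ columns. For symmetric $H$, let $\mathcal W(H)$ be the law of $H+(G+G^\top)/\sqrt2$, where $G$ is a standard $d\times d$ matrix. The *spiked covariance model* (Johnstone, 2001) and the *spiked Wigner model* are
$$
\mathcal C(I+\theta uu^\top,n)\qquad\text{and}\qquad \mathcal W(\lambda uu^\top), \tag{1}
$$
where $u$ is an unknown unit vector, often assumed sparse.

Under the correspondence $\lambda=\theta\sqrt n$, the two models have the same spectral transition (Baik et al., 2005; Féral and Péché, 2007). The best known algorithms for sparse $u$ also behave alike (Ding et al., 2024). This raises the question of whether the models are computationally equivalent for all $n\ge d$: can a sample from either be turned efficiently into a sample from the other, without knowledge of $u$?

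Rescaling the sample covariance matrix works only for very large $n$, since a Wishart matrix is close to a Wigner matrix in total variation only if $n\gg d^3$ (Jiang and Li, 2015; Bubeck et al., 2016). Reductions from planted clique to sparse principal components were developed by Berthet and Rigollet (2013), Gao et al. (2017), Brennan et al. (2018) and Brennan and Bresler (2019). Their Gaussian constructions use either this Wishart approximation or random rotations, which attain $\theta\approx\lambda/\sqrt n$ in restricted regimes. The closest work is that of Bresler and Harbuzova (2025), who took up the equivalence problem directly. Using a perturbation analysis of Gram–Schmidt orthogonalization, they reduced the sparse covariance model to the sparse Wigner model and obtained equivalence in part of the parameter range. To our knowledge, the problem for general $n\ge d$ has remained open.

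A related question concerns covariance matrices without a spike structure. Butucea et al. (2024) prove Le Cam equivalence with a Gaussian mean model when the covariance matrix is close to a known linear space. Their equivalence is lossless, but the dimension of that space must grow more slowly than the tenth root of the number of observations.

Our approach comes from spatial statistics. Vecchia (1988) writes a Gaussian density as a product of one-step conditional densities and replaces each by a simpler one. Let the exact factors have means $\mu_i$ and variances $v_i$, and let the replacements have means $\tilde\mu_i$ and variances $\tilde v_i$. Zhang, Tang and Banerjee (2021) transfer inference between the two laws by controlling
$$
\sum_i\frac{E(\mu_i-\tilde\mu_i)^2}{\tilde v_i}
\qquad\text{and}\qquad
\sum_i\Big(\frac{v_i}{\tilde v_i}-1\Big)^2 . \tag{2}
$$

We apply this comparison to $m$ successively less noisy copies of the data matrix. Such a sequence is a discrete form of stochastic localization (Eldan, 2013; El Alaoui and Montanari, 2022). We keep the exact predictors and replace the prediction variances by a known constant. The first sum in (2) then vanishes, and the second is of order $1/m$. The modified law is a sequence of linear regressions with observed designs and white errors. Each regression can be converted into a direct observation of its coefficient matrix, and conversely.

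Section II uses this construction to prove the equivalence of the models in (1), which is Theorem 1. Section III treats general covariance matrices. Section IV derives consequences for thresholds, Le Cam's distance and planted clique hardness, and Section V lists what remains open.

## II. Reductions for Spiked Models

### 2.1 Reductions and noisy products

Let $\mathcal A$ and $\mathcal B$ be families of laws indexed by the same unknown parameter. We write $\mathcal A\to\mathcal B$ *with error $\varepsilon$* if one randomized algorithm has the following property: for every parameter value, it maps a draw from $\mathcal A$ to an output whose law is within $\varepsilon$ of $\mathcal B$ in total variation. The algorithm may depend on $d,n,\theta,\lambda$ and must run in time polynomial in $n$ and $d$. As is customary, real arithmetic, elementary functions and Gaussian draws have unit cost. Errors add under composition.

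The letters $G,G',G_j$ denote independent standard matrices. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_F$ for the Frobenius norm. If $G$ is $d\times n$ with $d\le n$, then for every $x>0$,
$$
\Pr\{\|G\|>\sqrt n+\sqrt d+x\}\le e^{-x^2/2},\qquad
\Pr\{\sigma_{\min}(G)<\sqrt n-\sqrt d-x\}\le e^{-x^2/2} \tag{3}
$$
(Davidson and Szarek, 2001, Theorem II.13).

Let $\mathcal D(H,\tau)$ be the law of the $d\times d$ matrix $H+\tau^{-1/2}G$. We call $\tau$ the *precision*; it can always be lowered by adding noise. For symmetric $H$ and $\lambda>0$, there are exact reductions
$$
\mathcal W(\lambda H)\ \rightleftarrows\ \mathcal D(H,\lambda^2/2). \tag{4}
$$
They are $Y\mapsto\lambda^{-1}\{Y+(G'-G'^\top)/\sqrt2\}$ and $Z\mapsto\lambda(Z+Z^\top)/2$. The first is valid because the symmetric and antisymmetric parts of a standard matrix are independent.

The next lemma collects three known operations. The first is Gaussian cloning (see Brennan et al., 2018). The other two are instances of the comparison of linear normal experiments (Hansen and Torgersen, 1974).

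**Lemma 1.** *Let $X$ be a known $d\times n$ matrix and let $s>0$. The following can be done exactly, without knowledge of $H$.*

1. *From $Z\sim\mathcal D(H,\sum_j\tau_j)$, produce independent $Z_j\sim\mathcal D(H,\tau_j)$.*
2. *If $\|X\|^2\le\tau s^2$, produce from $Z\sim\mathcal D(H,\tau)$ a matrix distributed as $HX+sG$.*
3. *If $XX^\top\succeq\tau s^2I$, produce from $V=HX+sG$ a draw from $\mathcal D(H,\tau)$.*

*Proof.* For part 1, draw independent $E_j\sim\mathcal D(0,\tau_j)$ and put $\bar E=\sum_j\tau_jE_j/\sum_j\tau_j$. The differences $E_j-\bar E$ are independent of $\bar E$, which has the law of $Z-H$. Hence $Z_j=Z+E_j-\bar E$ have the required joint law.

For parts 2 and 3, output respectively
$$
ZX+G'\big(s^2I-\tau^{-1}X^\top X\big)^{1/2}
\quad\text{and}\quad
VX^\top(XX^\top)^{-1}+G'\big(\tau^{-1}I-s^2(XX^\top)^{-1}\big)^{1/2}.
$$
The means are $HX$ and $H$. The rows are independent and Gaussian, with covariances $s^2I$ and $\tau^{-1}I$. Cholesky factors may be used as the square roots. $\square$

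We will apply parts 2 and 3 repeatedly, with $X$ depending on earlier steps. The algorithm tests the condition on $X$ and stops if it fails. For the analysis, consider an *ideal run* in which, after a failed test, an oracle supplies an output with the stated conditional law. In the ideal run, the noise matrices of the successive outputs are independent. The real run differs from it with probability at most the probability that some test fails in the ideal run.

Throughout, $a>0$ is an arbitrary fixed exponent, $n\ge3$, and
$$
\rho_0=\sqrt{(6a+4)\log n}.
$$
Constants, including the degree of the running time, may depend on $a$. Since errors are stated as $O(n^{-a})$, we may assume in the proofs that $n$ is large.

### 2.2 Conversion of the signal

We allow the spike to be any orthogonal projection $P$. The case $P=uu^\top$ is (1), and $P=0$ is the null hypothesis.

**Theorem 1.** *Let $d\le n$ and $-1/2\le\theta\le1$. For a sufficiently large constant $C=C(a)$, put $\rho=C\sqrt{\log n}$ and*
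$$
\lambda_-=\frac{|\theta|\,(\sqrt n-\sqrt d-\rho)_+}{1+2|\theta|},\qquad
\lambda_+=|\theta|\,(1+2|\theta|)\,(\sqrt n+\sqrt d+\rho).
$$
*Let the unknown parameter $P$ range over all orthogonal projections of $\mathbb R^d$.*

*(a) If $0\le\lambda\le\lambda_-$, then $\mathcal C(I+\theta P,n)\to\mathcal W(\lambda P)$ with error $O(n^{-a})$.*

*(b) If $\lambda\ge\lambda_+$, then $\mathcal W(\lambda P)\to\mathcal C(I+\theta P,n)$ with error $O(n^{-a})$.*

*(c) If $P$ is restricted to rank at most one and $0\le\lambda\le|\theta|\sqrt n/7$, then $\mathcal C(I+\theta P,n)\to\mathcal W(\lambda P)$ with error $O(|\theta|+n^{-a})$.*

Part (c) is needed only when $n/d$ is close to one. The bound $\theta\le1$ includes the whole range below the spectral threshold $\sqrt{d/n}$.

The main step of the proof is the following lemma, which holds for any covariance matrix. For an integer $m\ge2$, put $t_j=j/m$ and
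$$
F_m(x)=\frac{2}{m-1}\sum_{j=1}^{m-1}t_j\,\frac{x-1}{1+t_j(x-1)},\qquad x>0 .
$$
The weights $2t_j/(m-1)$ sum to one.

**Lemma 2.** *Suppose that $\Sigma\succeq\beta I$ and $\|\Sigma-I\|\le\beta\kappa$, where $\beta\in(0,1]$ and $\kappa$ are known. Suppose also that $b=\sqrt\beta\,(\sqrt n-\sqrt d-\rho_0)>0$. Let $m=\lceil n^{2a+2}\rceil\ge2\kappa$. Then*
$$
\mathcal C(\Sigma,n)\to\mathcal D\Big(F_m(\Sigma),\ \frac{m-1}{2m}\,b^2\Big)
$$
*with error $(\kappa+2)n^{-a}$.*

*Proof.* Let $X\sim\mathcal C(\Sigma,n)$ and $Q=\Sigma-I$. Sample a $d\times n$ matrix $B$ of independent Brownian motions at the times $t_j$, and set
$$
Y_j=t_jX+B_{t_j}-t_jB_1,\qquad j=1,\dots,m .
$$
The columns form independent Gaussian sequences. For $i\le j$, the covariance between corresponding columns of $Y_i$ and $Y_j$ is
$$
t_it_j\Sigma+t_i(1-t_j)I=t_i(I+t_jQ). \tag{5}
$$

Put $M_j=Q(I+t_jQ)^{-1}$. Since $I+t_jQ\succeq\beta I$, we have $\|M_j\|\le\kappa$. Moreover,
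$$
I+M_j/m=(I+t_{j+1}Q)(I+t_jQ)^{-1}.
$$
By (5), the prediction error $Y_{j+1}-(I+M_j/m)Y_j$ is uncorrelated with $Y_1,\dots,Y_j$, and hence independent of them. Its columns have covariance
$$
t_{j+1}(I+t_{j+1}Q)-t_j(I+t_{j+1}Q)^2(I+t_jQ)^{-1}=\frac1m\Big(I+\frac{M_j}{m}\Big).
$$

Let $p$ be the law of $(Y_1,\dots,Y_m)$. Define $\tilde p$ by keeping the law of $Y_1$ and all the predictors, while replacing each prediction covariance by $I/m$. Under $\tilde p$,
$$
m(Y_{j+1}-Y_j)=M_jY_j+\sqrt m\,G_j,\qquad j=1,\dots,m-1, \tag{6}
$$
with $G_j$ independent of the past. We use the chain rule for the Kullback–Leibler divergence and the inequality $x-\log(1+x)\le x^2$ for $x\ge-1/2$ to obtain
$$
\mathrm{KL}(p\,\|\,\tilde p)
=\frac n2\sum_{j=1}^{m-1}\operatorname{tr}\Big\{\frac{M_j}m-\log\Big(I+\frac{M_j}m\Big)\Big\}
\le\frac n2\sum_{j=1}^{m-1}\frac{\|M_j\|_F^2}{m^2}
\le\frac{nd\kappa^2}{2m}.
$$
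The middle bound is half the second sum in (2). By Pinsker's inequality, the total variation distance between $p$ and $\tilde p$ is at most $\varepsilon=\kappa n^{-a}/2$.

The algorithm applies part 3 of Lemma 1 to each regression in (6), with design $Y_j$, $s^2=m$ and $\tau_j=t_jb^2/m$. Call the outputs $Z_j$. It returns $\sum_j\tau_jZ_j/\sum_j\tau_j$. In the ideal run under $\tilde p$, the $Z_j$ are independent with laws $\mathcal D(M_j,\tau_j)$, so the returned matrix has exactly the stated law.

The test at step $j$ is $Y_jY_j^\top\succeq t_jb^2I$. By (3) and (5), some test fails under $p$ with probability at most $me^{-\rho_0^2/2}\le2n^{-a}$. Under $\tilde p$ this probability is larger by at most $\varepsilon$. Replacing $\tilde p$ by $p$ as the input law costs a further $\varepsilon$. The total error is at most $2\varepsilon+2n^{-a}$. $\square$

We can now prove the theorem.

*Proof of Theorem 1.* The cases $\theta=0$ and $\lambda=0$ are trivial, and we exclude them.

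*(a)* Apply Lemma 2 with $\Sigma=I+\theta P$, $\beta=\min(1,1+\theta)$ and $\kappa=1$. Since $F_m(1)=0$, we have $F_m(\Sigma)=F_m(1+\theta)P$. If $\theta>0$, then $F_m(1+\theta)\ge\theta/(1+\theta)$. If $\theta<0$, then $|F_m(1+\theta)|\ge|\theta|$ and $\sqrt\beta\ge1/(1+2|\theta|)$. Dividing the output by $F_m(1+\theta)$ therefore gives $\mathcal D(P,\tau)$ with
$$
\sqrt{2\tau}\ \ge\ \sqrt{1-1/m}\ \frac{|\theta|(\sqrt n-\sqrt d-\rho_0)}{1+2|\theta|}\ \ge\ \lambda_- ,
$$
provided that $\rho\ge\rho_0+1$. The claim follows from (4).

*(b)* Here we generate regressions like (6) instead of solving them. Put $m=n$, $t_j=j/m$ and
$$
\gamma=\frac{\theta}{m-1},\qquad A_j=1+(j-1)\gamma,\qquad c_j=\sqrt{1+2\gamma/A_j}-1 .
$$
Consider the recursion
$$
Y_1=m^{-1/2}G_0,\qquad Y_{j+1}=Y_j+c_jPY_j+m^{-1/2}G_j,\qquad j=1,\dots,m-1. \tag{7}
$$
We have $A_1=1$ and
$$
(1+c_j)^2t_jA_j+\frac1m=t_j(A_j+2\gamma)+\frac1m=t_{j+1}A_{j+1}.
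$$
By induction, the columns of $Y_j$ are independent and Gaussian, with covariance $t_j\{I+(A_j-1)P\}$. Since $A_m=1+\theta$, the matrix $Y_m$ has exactly the law $\mathcal C(I+\theta P,n)$.

We carry out step $j$ of (7) by part 2 of Lemma 1, with $X=c_jY_j$ and $s^2=1/m$, using a fresh observation of $P$ with precision
$$
\tau_j=m\,c_j^2\,t_j\max(1,A_j)\,(\sqrt n+\sqrt d+\rho_0)^2 .
$$
By (3), some test fails with probability at most $me^{-\rho_0^2/2}\le n^{-a}$.

It remains to add up the precisions. Because $A_j$ lies between $1$ and $1+\theta\ge1/2$,
$$
|c_j|\le\{1+O(1/m)\}\frac{|\gamma|}{A_j},\qquad \frac{\max(1,A_j)}{A_j^2}\le(1+2|\theta|)^2 .
$$
Using $\sum_{j<m}t_j=(m-1)/2$, we get
$$
\sum_{j=1}^{m-1}\tau_j\le\{1+O(1/n)\}\,\frac{\theta^2}{2}(1+2|\theta|)^2(\sqrt n+\sqrt d+\rho_0)^2\le\frac{\lambda_+^2}{2}
$$
when $C$ is large. By (4) and part 1 of Lemma 1, one draw from $\mathcal W(\lambda P)$ supplies all the observations needed.

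*(c)* Append $3n$ standard columns to the data, and multiply on the right by a Haar orthogonal matrix of order $4n$. We claim that the resulting law is within $O(|\theta|)$ of $\mathcal C(I+\theta P/4,4n)$. Given the claim, part (a) applies with a value of $\lambda_-$ that is at least $|\theta|\{\sqrt n-O(\sqrt{\log n})\}/6$, which proves (c).

The two laws agree when $P=0$, so let $P=uu^\top$. Under both, the rows in directions orthogonal to $u$ are standard and independent of the row in direction $u$, and that row is spherically symmetric. It is therefore enough to compare the laws of its squared norm.

Suppose that $\theta>0$. Both laws are then mixtures of noncentral $\chi^2_{4n}$ laws, with noncentralities distributed as $\theta\chi^2_n$ and $\theta\chi^2_{4n}/4$. These have equal means and standard deviations $O(\theta\sqrt n)$.

Let $h_k$ be the $\chi^2_k$ density. Since $h_{k+2}(x)=xh_k(x)/k$, we have $\|h_{k+2}-h_k\|_{L^1}\le\sqrt{2/k}$. The density with noncentrality $\nu$ is $\sum_i\pi_ih_{4n+2i}$, where $\pi$ is the Poisson law with mean $\nu/2$. Its derivative in $\nu$ is
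$$
\tfrac12\sum_i\pi_i\,(h_{4n+2i+2}-h_{4n+2i}),
$$
which has $L^1$ norm $O(n^{-1/2})$. The two mixtures are thus within $O(\theta)$ of each other.

If $\theta<0$, divide the squared norm by $1+\theta$ and put $\eta=|\theta|/(1+\theta)$. The noncentralities become $\eta\chi^2_{3n}$ and $3\eta\chi^2_{4n}/4$, and the same argument applies. $\square$

The leading constant in Theorem 1 cannot be improved, even with unlimited computation. Suppose that $d\ge2$, $\theta\to0$ and $|\theta|\sqrt n\to\infty$. Take two unit vectors at an angle whose sine is $1/(|\theta|\sqrt n)$, and let $\Sigma,\Sigma'$ be the corresponding covariance matrices. The nonzero eigenvalues of $\Sigma^{-1/2}(\Sigma'-\Sigma)\Sigma^{-1/2}$ are $\pm\{1+o(1)\}n^{-1/2}$. By the central limit theorem, the log likelihood ratio converges to $N(-1/2,1)$, so the total variation distance tends to $2\Phi(1/2)-1$. For the two Wigner laws, the distance equals $2\Phi\{\lambda/(2|\theta|\sqrt n)\}-1$. Randomization cannot increase total variation. Hence vanishing error requires $\lambda\le\{1+o(1)\}|\theta|\sqrt n$ in direction (a), and $\lambda\ge\{1-o(1)\}|\theta|\sqrt n$ in direction (b).

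## III. Reductions for General Covariance Matrices

For a spiked matrix, $F_m(\Sigma)$ is a multiple of $\Sigma-I$. In general it is a nonlinear function of $\Sigma$, which need not inherit properties such as sparsity. We now show that this nonlinearity can be removed.

**Theorem 2.** *Let $\Lambda\subset(0,\infty)$ be a compact interval, and let $\psi(x)$ be $x$, $1/x$ or $\log x$. Let $\Sigma$ range over all symmetric matrices with spectrum in $\Lambda$. There is a constant $C=C(\Lambda,a)$ such that, whenever $n\ge Cd\log n$,*
$$
\mathcal D(\psi(\Sigma),Cn)\ \to\ \mathcal C(\Sigma,n)\ \to\ \mathcal D(\psi(\Sigma),n/C),
$$
*each with error $O(n^{-a})$.*

The same two algorithms serve every subclass of these matrices, such as banded or sparse covariance matrices and Gaussian graphical models. For any such class and any loss with values in $[0,1]$, the minimax risk from $n$ samples lies between the minimax denoising risks at precisions $Cn$ and $n/C$, up to $O(n^{-a})$. Polynomial-time procedures transfer in the same way.

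The proof rests on the following proposition, which converts a noisy observation of $H$ into one of $f(H)$. It runs the recurrence of Clenshaw (1955) with noisy products. A second run then makes the accumulated noise white.

**Proposition 1.** *Let $f$ be real analytic near a compact interval, and computable there to accuracy $\delta$ in time polynomial in $1/\delta$. Let $H$ range over the symmetric matrices with spectrum in that interval. There is a constant $C$ such that, for $d\le n$ and $0<\tau\le n^2$,*
$$
\mathcal D\big(H,\ C\{\tau+(d+\log n)\log n\}\big)\to\mathcal D(f(H),\tau)
$$
*with error $O(n^{-a})$.*

*Proof.* An affine change of $H$ alters the precision by a constant factor, so we take the interval to be $[-1,1]$. For a function $g$ on this interval, write $g(\cos\omega)=\sum_{j\in\mathbb Z}\hat g_je^{\mathrm ij\omega}$. Analyticity gives $|\hat f_j|\le Cq^{|j|}$ for some $q<1$. Fix $r\in(q,1)$ and put
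$$
w_j=r^{|j|}(1+|j|)^{-2},\qquad \|g\|_w=\sup_j|\hat g_j|/w_j .
$$
Since $\sum_iw_iw_{j-i}\le C_0w_j$, we have $\|gh\|_w\le C_0\|g\|_w\|h\|_w$.

Let $U_j(\cos\omega)=\sin\{(j+1)\omega\}/\sin\omega$ be the Chebyshev polynomials of the second kind, so that $|U_j|\le j+1$ on $[-1,1]$. If $\|g\|_w<\infty$, then
$$
g=\sum_{j\ge0}\alpha_jU_j,\qquad \alpha_j=\hat g_j-\hat g_{j+2},\qquad|\alpha_j|\le2\|g\|_ww_j .
$$

Define $v=\sum_{j\ge0}w_j^2U_j^2$. The identity
$$
U_j(\cos\omega)^2=\sum_{|k|\le j}(j+1-|k|)e^{2\mathrm ik\omega}
$$
shows that the odd coefficients of $v$ vanish and that $0\le\hat v_{2k}\le Cw_k^2\le Cw_{2k}$. Thus $\|v\|_w<\infty$. Fix $K>2C_0\|v\|_w$. By the binomial series, the function $h=(K-2v)^{1/2}$ also satisfies $\|h\|_w<\infty$.

*The recurrence.* Let $J=\lceil C_1\log n\rceil$, with $C_1$ to be chosen. Given $g$, a $d\times d$ matrix $X$ and $s>0$, set $B_{J+1}=B_{J+2}=0$ and
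$$
B_j=2HB_{j+1}-B_{j+2}+\alpha_jX+sw_jG_j,\qquad j=J,\dots,0. \tag{8}
$$
By part 2 of Lemma 1, step $j$ can be carried out from a fresh observation of $H$ with precision at least $4\|B_{j+1}\|^2/(sw_j)^2$. The relation $U_k(x)=2xU_{k-1}(x)-U_{k-2}(x)$ gives
$$
B_j=\sum_{i=j}^JU_{i-j}(H)\,(\alpha_iX+sw_iG_i). \tag{9}
$$

We make two independent runs of (8). Put $R=2\sqrt d+\rho_0$. By (3), all the standard matrices in the two ideal runs have norm at most $R$, except with probability $O(n^{-a})$. We allocate precision according to the bounds that hold on this event.

The first run uses $g=f$, $X=I$ and $s=s_0=(K\tau)^{-1/2}$. Since $w_i\le w_jr^{i-j}$ for $i\ge j$, (9) gives $\|B_{j+1}\|\le C(q^j+s_0w_jR)$. Precision $C(\tau q^{2j}/w_j^2+R^2)$ therefore suffices at step $j$. As $q<r$, these precisions sum to $O(\tau+JR^2)$.

The second run uses $g=h$, a standard matrix $X$ and $s=1$. Here $\|B_{j+1}\|\le Cw_jR$, so the precisions sum to $O(JR^2)$.

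Since $JR^2=O\{(d+\log n)\log n\}$, part 1 of Lemma 1 supplies all the observations for both runs.

*The output.* Return $B_0^{(1)}+s_0B_0^{(2)}$, where the superscript indicates the run. Let $f_J,h_J,v_J$ be the series for $f,h,v$ truncated after the term $j=J$. By (9), the ideal output is Gaussian with mean $f_J(H)$, and its columns are independent with covariance
$$
s_0^2\,(h_J^2+2v_J)(H).
$$
The three truncation errors are $O(r^J)$, uniformly on $[-1,1]$, and $s_0^2(h^2+2v)=1/\tau$. The divergence of the ideal output from $\mathcal D(f(H),\tau)$ is therefore $O\{(\tau d+d^2)r^{2J}\}$. This is $O(n^{-2a})$ when $C_1$ is large, and Pinsker's inequality gives the stated error.

Finally, the $\alpha_j$ are integrals of fixed smooth functions. Riemann sums compute them in polynomial time to within $w_J$, which is an inverse polynomial in $n$. Errors of this size preserve all the bounds above: in the first run, use the finer tolerance $\min(w_J,q^J)$. $\square$

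*Proof of Theorem 2.* Define
$$
F(x)=\int_0^1\frac{2t(x-1)}{1+t(x-1)}\,dt .
$$
This function is analytic on $(0,\infty)$, and $F'(x)=\int_0^12t\{1+t(x-1)\}^{-2}dt>0$. Also $|F_m-F|=O(1/m)$ on $\Lambda$. In Lemma 2, replacing $F_m$ by $F$ therefore costs $O(\sqrt{nd}/m)$ in total variation. We obtain $\mathcal C(\Sigma,n)\to\mathcal D(F(\Sigma),cn)$ for some $c=c(\Lambda)>0$.

Now apply Proposition 1 with $f=\psi\circ F^{-1}$ on $F(\Lambda)$ and $\tau=n/C$. When $C$ and $n$ are large and $n\ge Cd\log n$, the precision it requires is below $cn$. This proves the second reduction.

For the first, let $s^2=\frac12\min\Lambda$. Apply Proposition 1 on $\psi(\Lambda)$ with
$$
f=(\psi^{-1}-s^2)^{1/2},\qquad \tau=(\sqrt n+\sqrt d+\rho_0)^2/s^2 .
$$
This uses precision $O(n)$ and yields $\mathcal D((\Sigma-s^2I)^{1/2},\tau)$. Draw a standard $d\times n$ matrix $G'$. By (3) and part 2 of Lemma 1, we can produce $(\Sigma-s^2I)^{1/2}G'+sG$ with error $O(n^{-a})$. Its law is $\mathcal C(\Sigma,n)$. $\square$

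The condition on $n$ in Theorem 2 is necessary up to the logarithm, because simulating even one sample requires precision of order $d$.

**Proposition 2.** *Suppose that, as $d\to\infty$, some randomization maps $\mathcal D(\Sigma,\tau)$ to $\mathcal C(\Sigma,1)$ with error $o(1)$, uniformly over $\|\Sigma-I\|\le1/2$. Then $\liminf\tau/d\ge1/36$.*

*Proof.* Write $\operatorname{sym}A=(A+A^\top)/2$. Draw $\Sigma=I+H$ with $H=\sigma\operatorname{sym}G$ and $\sigma=1/(6\sqrt d)$. By (3), $\|H\|\le1/2$ with probability tending to one. In probability, $d^{-1}\operatorname{tr}H\to0$ and $d^{-1}\operatorname{tr}H^2\to1/72$. Hence, if $x\sim N(0,\Sigma)$ and $e=x/\|x\|$, then $e^\top He\to1/72$ in probability. The simulated sample must have the same property.

Given $Z\sim\mathcal D(\Sigma,\tau)$, the matrix $H$ is Gaussian with mean
$$
\bar H=\frac{\sigma^2}{\sigma^2+1/\tau}\operatorname{sym}(Z-I).
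$$
This mean is distributed as $\sigma^2(\sigma^2+1/\tau)^{-1/2}\operatorname{sym}G$, so $\|\bar H\|\le\sqrt{\tau/d}/12$ with probability tending to one. For any unit vector $e$ computed from $Z$ and independent randomness, $E\{e^\top(H-\bar H)e\}^2\le\sigma^2\to0$. Therefore $\liminf\sqrt{\tau/d}/12\ge1/72$. $\square$

## IV. Consequences

We first state the answer to the equivalence problem in terms of the correspondence $\lambda=|\theta|\sqrt n$.

**Corollary 1.** *Let $n\to\infty$, $d\le n$, $-1/2\le\theta\le1$ and $\lambda=|\theta|\sqrt n$. Let $P$ range over the projections of rank at most one.*

1. *If $n\ge2d$ or $\theta\to0$, then with vanishing error*
$$
\mathcal W(7\lambda P)\to\mathcal C(I+\theta P,n)\to\mathcal W(\lambda P/12).
$$
*In all cases this holds with $12$ replaced by any sequence tending to infinity.*
2. *If $n/d\to\infty$ and $\theta\to0$, then $7$ and $12$ can be replaced by $1+o(1)$.*
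3. *Both reductions $\mathcal W(\lambda P)\rightleftarrows\mathcal C(I+\theta P,n)$ hold with error*
$$
O\big(|\theta|\sqrt{d+\log n}+\theta^2\sqrt n+n^{-1}\big).
$$

*Proof.* For large $n$ we have $\lambda_+\le7\lambda$, and $\lambda_-\ge\lambda/12$ if $n\ge2d$. If $\theta\to0$, use Theorem 1(c). In the remaining case, first replace the data $X$ by $\sqrt\eta X+\sqrt{1-\eta}\,G$. This changes $\theta$ to $\eta\theta$, and $\eta$ may tend to zero arbitrarily slowly.

Parts 2 and 3 follow from $|\lambda_\pm-\lambda|=O(|\theta|\sqrt{d+\log n}+\theta^2\sqrt n)$. For part 3 we also use that $\mathcal W(\lambda P)$ and $\mathcal W(\lambda'P)$ are within $|\lambda-\lambda'|$ in total variation. $\square$

These reductions hold for each $u$ separately. They therefore transfer algorithms and hardness results for detection and for recovery, under every prior on $u$. In the setting of part 2, sharp computational thresholds must agree, including their constants. By part 3, if $\lambda=O(\sqrt d)$ and $n\gg d^2$, then Le Cam's distance between the two models tends to zero. This includes sample sizes $n\ll d^3$, at which the rescaled Wishart law is asymptotically singular to the Wigner law.

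Our second application concerns planted clique. The problem $\mathrm{PC}(N,k)$ is to distinguish a uniformly random graph on $N$ vertices from one with a clique added on a uniformly random set of $k$ vertices. For positive spikes, tight hardness results are due to Brennan and Bresler (2019). For negative spikes, the reduction of Brennan and Bresler (2020) starts from a bipartite variant and requires $k=o(n^{1/6})$. The next result treats both signs and reaches $k=o(n^{1/2})$.

**Corollary 2.** *Let $N\to\infty$, $k=o(\sqrt N)$, $\min(n,d)\ge4N$ and $|\theta|\le k/(28\sqrt{n\log N})$. Then $\mathrm{PC}(N,k)$ reduces, with vanishing error, to testing $\mathcal C(I,n)$ against $\mathcal C(I+\theta uu^\top,n)$. Here $u=\mathbf 1_S/\sqrt k$ for a uniformly random $k$-subset $S$ of the coordinates.*

*Proof.* The passage from a graph to a Wigner matrix follows Ma and Wu (2015) and Brennan et al. (2018, 2019). We include it for completeness.

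Add $3N$ vertices, and decide every new edge by a fair coin. Draw $T\sim\mathrm{Bin}(4N,1/2)$. On the diagonal of the adjacency matrix, put ones at the old vertices and at $(T-N)_+$ randomly chosen new vertices, and zeros elsewhere. Then permute the vertices uniformly.

We may ignore the event $T<N$, whose probability vanishes. Under the null hypothesis, the entries on and above the diagonal are independent fair bits. Under the alternative, condition on the permuted clique $S$. The diagonal has ones on $S$ and on a uniformly random set of $T-k$ other vertices, independently of the edges. The law of $T-k$ is within $O(k/\sqrt N)$ of $\mathrm{Bin}(4N-k,1/2)$. Thus, up to vanishing error, the entries are ones on $S\times S$ and independent fair bits elsewhere.

Let $\mu=1/(4\sqrt{\log N})$, and let $\phi$ be the standard normal density. On and above the diagonal, replace each one by a draw from $N(\mu,1)$. Replace each zero by a draw from the density proportional to $\{2\phi(x)-\phi(x-\mu)\}_+$, obtained by rejection sampling from $\phi$ with at most $N$ trials. The omitted negative part has mass at most
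$$
1-\Phi\big(\mu^{-1}\log2-\mu/2\big)=O(N^{-3}),
$$
so a fair bit becomes $N(0,1)$ up to this error. Add a further $N(0,1)$ variable to each diagonal entry and complete the matrix symmetrically.

Up to vanishing error, we now have $\mathcal W(0)$ or $\mathcal W(\mu k\,uu^\top)$ in dimension $4N\le n$. Since $\lambda_+\le7|\theta|\sqrt n\le\mu k$, Theorem 1(b) applies. Finally, append $d-4N$ standard rows and permute the rows uniformly. $\square$

## V. Conclusions and Future Work

When Gaussian data are revealed in many small steps, the information about their covariance moves from the prediction variances into the predictors. This makes the spiked covariance and spiked Wigner models computationally equivalent for $n\ge d$. For $n\ge Cd\log n$, it also makes inference on any well-conditioned covariance matrix equivalent to matrix denoising, up to constants.

Several questions remain. We do not know whether the logarithm in Theorem 2 can be removed. When $n/d$ is bounded, our reductions lose a constant factor, so they do not match the two spectral thresholds exactly. We have also not treated equivalence for $n\ll d$, or negative spikes with $\theta$ close to $-1$, where the precision required by the recursion (7) diverges.
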